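\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{ml}{Main Lemma}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{On the non-removability of Julia sets with Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact set is conformally removable if every homeomorphism of the sphere which is conformal off the set is a M\"obius transformation. Many polynomial Julia sets are known to be removable. We prove that a connected and locally connected polynomial Julia set with a Siegel disk never is. In particular, for almost every $\theta$ the Julia set of $e^{2\pi i\theta}z+z^2$ is a non-removable set of zero area. The proof resembles trans-quasiconformal Siegel surgery, but works off the Julia set and needs no arithmetic condition.
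\end{abstract}

\maketitle

\section{Introduction}

Trans-quasiconformal surgery rests on the fact that unbounded dilatation does no harm if it is confined to sets of small area. Petersen and Zakeri \cite{PZ} applied it to quadratic Siegel disks. Zhang \cite{Zh} removed its dependence on puzzles, and so extended it to premodels without free critical points. Here we use a construction resembling this surgery to answer a question on conformal removability.

We begin by recalling the quadratic case. Let $0<\theta<1$ be irrational, with continued fraction $[a_1,a_2,\dots]$, and let $P_\theta(z)=e^{2\pi i\theta}z+z^2$. For a suitable real $t$, the Blaschke product $B(z)=e^{it}z^2(z-3)/(1-3z)$ is conjugate on the unit circle to the rotation $R_\theta$. Extend the conjugacy to a homeomorphism $\kappa$ of the closed unit disk and put
$$
F_\theta(z)=
\begin{cases}
B(z)&\text{if } |z|\ge 1,\\
\kappa^{-1}\circ R_\theta\circ\kappa(z)&\text{if } |z|\le 1.
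\end{cases}
$$
The components of the iterated preimages of the unit disk are called drops. The boundary $J(F_\theta)$ of the basin of infinity is locally connected for every $\theta$ \cite{Pe}. The surgery consists in finding a homeomorphism of the sphere which is conformal in the basin of infinity, and which straightens the complex structures induced by $\kappa$ on all the drops. Suppose $\theta$ is of \emph{David type}, that is, $\log a_n=O(\sqrt n)$. This holds for almost every $\theta$. Then, for a suitable $\kappa$, an area estimate and David's theorem give such a homeomorphism in $W^{1,1}_{\rm loc}$, and it conjugates $F_\theta$ to $P_\theta$. As a consequence, $J(P_\theta)$ is locally connected and has zero area \cite{PZ}.

A compact set $X\subset\C$ is \emph{conformally removable} if every homeomorphism of the sphere which is conformal off $X$ is a M\"obius transformation. The Julia set is known to be removable for the following polynomials:
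\begin{itemize}
\item[1.] semi-hyperbolic polynomials \cite{CJY,Jo};
\item[2.] Collet--Eckmann polynomials \cite{GS,JS};
\item[3.] non-renormalizable quadratic polynomials all of whose cycles are repelling \cite{Ka};
\item[4.] geometrically finite polynomials with connected Julia set \cite{LMMN}, where the proof uses David surgery.
\end{itemize}
Sets of positive area, such as the Julia sets in \cite{AL,BC}, are not removable. Neither are Sierpi\'nski carpets \cite{Nt2}, which occur as Julia sets of rational maps but not of polynomials. As far as we know, the following two questions have remained open.

Q1. Is $J(P_\theta)$ removable when $\theta$ is the golden mean, or when $\theta$ is typical?

Q2. Is every polynomial Julia set of zero area removable?

The answer to both is negative.

\begin{thm}\label{thm1}
Let $P$ be a polynomial with a Siegel disk, of any period, whose Julia set $J$ is connected and locally connected. Then $J$ is not conformally removable. Moreover, for every $\eta>0$ there is a homeomorphism $h$ of the sphere, conformal off $J$ and not M\"obius, such that the complement of $h(J)$ has spherical area less than $\eta$.
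\end{thm}

\begin{cor}\label{cor1}
If $\theta$ is of David type, then $J(P_\theta)$ has zero area and is not conformally removable. The Julia set of a quadratic polynomial with a cycle of Siegel disks of David type is not conformally removable.
\end{cor}

For $\theta$ of bounded type, $J(P_\theta)$ is even porous, and has Hausdorff dimension less than two \cite{Mc}. We do not treat Julia sets which are not locally connected.

Our construction also shows that the surgery can always be carried out if no regularity is required across the Julia set.

\begin{thm}\label{thm2}
For every irrational $\theta$ and every extension $\kappa$, there is a homeomorphism $h$ of the sphere such that $h\circ F_\theta\circ h^{-1}$ is holomorphic off $h(J(F_\theta))$. It can be chosen so that $h(J(F_\theta))$ has positive area.
\end{thm}

The plan of the proof comes from \cite{PZ} and resembles that of \cite{Zh}. We prescribe a complex structure on every drop, allow the dilatation to grow without bound, and compensate by estimating the area of the set which carries it. As in \cite{Zh}, we use no puzzles, and we need the dynamics near the drops to be unaffected by free critical points. We arrange this by keeping only the drops which are joined to the Siegel disk by finite chains. Our area estimate, however, is different from the Vitali-type estimate of \cite{Zh}. It comes from covering the set of external angles of the Siegel disk by $O(k)$ arcs of total length $O(2^{-k})$. For $P_\theta$ this set is the rotation Cantor set described in \cite{BS}.

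Such a set has zero logarithmic capacity. The principle that conformal maps are flexible on boundary sets of zero capacity is due to Bishop \cite{Bi2,Bi3}, and Theorem~\ref{thm3} below is modeled on his flexible curves \cite{Bi1}. Functions which are nearly constant on each complementary component are used by Ntalampekos \cite{Nt1} in his work on the non-removability of the Sierpi\'nski gasket.

\section{Outline of the proof of Theorem 1}

We write $\Ch$ for the Riemann sphere, $\Delta$ for the open unit disk and $\T$ for the unit circle. Distances, diameters and areas in $\Ch$ are spherical. A point $e^{y+ix}$ with $y\ge0$ is also written $(x,y)$, and sets such as $\{y\ge s\}$ include $\infty$.

Let $\Sigma\subset\C$ be a full, locally connected continuum, and let $A=\Ch\setminus\Sigma$. Let $\psi:\Ch\setminus\overline\Delta\to A$ be a Riemann map fixing $\infty$, extended continuously to $\T$.

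\begin{defi}\label{thin}
We call $\Sigma$ a \emph{thin tree of disks} if the components of its interior can be listed as $U_0,U_1,\dots$ so that
\begin{itemize}
\item[1.] each $\Sigma_n=\overline{U_0}\cup\dots\cup\overline{U_n}$ is connected,
\item[2.] each $E_n=\T\cap\psi^{-1}(\Sigma_n)$ has zero logarithmic capacity,
\item[3.] $\bigcup_n E_n$ is dense in $\T$.
\end{itemize}
\end{defi}

In \S3 we collect the background material. In \S4 we prove that the drops chained to a Siegel disk form a thin tree of disks. This is the only place where dynamics is needed.

Let $\Sigma$ be a thin tree of disks. Choose arbitrary orientation preserving homeomorphisms $\kappa_i:\overline{U_i}\to\overline\Delta$, which we call \emph{charts}. A map $h$ is said to be conformal on $U_i$ if $h\circ\kappa_i^{-1}$ is holomorphic and injective in $\Delta$. On $A$ we always use the standard structure. Theorems~\ref{thm1} and~\ref{thm2} are consequences of the next result.

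\begin{thm}\label{thm3}
Let $g:A\to\Ch$ and $g_0:U_0\to\C$ be conformal maps with disjoint images, with $g(\infty)=\infty$. Let $\eta>0$, and fix compact subsets of $A$ and of $U_0$. Then there is a homeomorphism $h$ of $\Ch$ which is conformal on $A$ and on every $U_i$, which is $\eta$-close to $g$ and to $g_0$ on these compact sets, and which satisfies
$$
\area h(\Ch\setminus\partial\Sigma)\le \area g(A)+\area g_0(U_0)+\eta .
$$
\end{thm}

To describe its proof we need the pinched disk model (Lemma~\ref{top}). The map $\psi$ extends to a continuous map $\pi:\Ch\to\Ch$ which sends $\overline\Delta$ onto $\Sigma$ by collapsing convex hulls. The set
$$
C_n=\pi^{-1}(\Sigma_n)
$$
is the Euclidean convex hull of $E_n$. We use the following terms.
\begin{itemize}
\item A \emph{wake of level $n$} is the closure of a component of $\T\setminus E_n$.
\item A \emph{cap of level $n$} is the convex hull of a wake of level $n$.
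\item A \emph{piece} is either a fiber $\pi^{-1}(z)$ with $z\in\partial\Sigma$, or the closure of some $\pi^{-1}(U_i)$.
\end{itemize}
We also fix a point $o\in\pi^{-1}(U_0)$. It is an interior point of every $C_n$.

\begin{defi}\label{adm}
A homeomorphism $h$ of $\Ch$ fixing $\infty$ is \emph{$(n,s,\epsilon)$-admissible} if
\begin{itemize}
\item[1.] $h$ is conformal on $U_0,\dots,U_n$ and on $\psi(\{y>s/2\})$,
\item[2.] $h\circ\pi$ maps every cap of level $n$, and every radial segment $\{x\}\times[y,y+s]$ with $y\ge0$, to a set of diameter less than $\epsilon$.
\end{itemize}
In this case we put $a(h)=\area h\big(\Sigma_n\cup\psi(\{y\ge s/2\})\big)$.
\end{defi}

In \S5 we obtain the homeomorphism of Theorem~\ref{thm3} as a limit of admissible ones, by repeated use of the following statement.

\begin{ml}
Let $h$ be $(n,s,\epsilon)$-admissible and let $0<\epsilon'\le\epsilon$. Then there is an $(n',s',\epsilon')$-admissible homeomorphism $h'$, with $n'>n$ and $s'<s/2$, such that
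\begin{itemize}
\item[1.] $\dist(h',h)\le6\epsilon$ on $\Ch$, and $\dist(h',h)\le\epsilon'$ on $\Sigma_n$,
\item[2.] $\dist\big(h'\psi(x,y),\,h\psi(x,y+s)\big)\le\epsilon'$ for all $y\ge\epsilon'$,
\item[3.] $a(h')\le a(h)+\epsilon'$.
\end{itemize}
\end{ml}

The Main Lemma is proved in \S6. There are three ingredients.

The first is a function which is large on a given finite part of the tree, small on average over $\T$, and almost constant on each piece. Its construction uses the condition on capacity.

\begin{lem}\label{height}
Let $n_1\ge0$ and $M\ge1$ be integers and let $m>0$. There is a continuous function $u:\Ch\to[0,M]$ such that
\begin{itemize}
\item[1.] $u$ is Lipschitz on $\T$ and harmonic in $\{y>0\}$, where $\partial u/\partial y\le m$, and $u(\infty)\le m$,
\item[2.] $u=M$ on $C_{n_1}$, and $u$ is non-increasing along each segment from $o$ to $\T$,
\item[3.] the oscillation of $u$ on each piece is at most $2$.
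\end{itemize}
\end{lem}

The second is an area estimate. We extend the conformal part of $h$ by thin fingers, which reach towards $h(\Sigma_n)$ to a depth proportional to $u$. The fingers carry a dilatation which may be very large, but which has a bound independent of $m$. Their area is $O(m)$. So the dilatation can be removed by a quasiconformal map close to the identity. By the third property of $u$, all the disks $U_i$ with $i>n$ can then be given very small images.

The third is an interpolation lemma. It allows us to make finitely many of these small disks conformal without moving the points where they touch. Results of this type go back to \cite{MT}.

\begin{lem}\label{interp}
Let $\zeta_1,\dots,\zeta_k$ and $\omega_1,\dots,\omega_k$ be two lists of distinct points of $\T$ in the same cyclic order. There is a continuous injection $\phi:\overline\Delta\to\overline\Delta$, holomorphic in $\Delta$, which sends each $\zeta_j$ to $\omega_j$ and all other points into $\Delta$.
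\end{lem}

\section{Locally connected continua and quasiconformal maps}

The facts in this section are known. For the first lemma see \cite[Expos\'e II]{DH1} and \cite{Do}. We use Euclidean convex hulls, which correspond to hyperbolic ones in the Klein model.

\begin{lem}\label{top}
Let $X\subset\C$ be a full, locally connected continuum with non-empty interior, and let $\psi$ be the Riemann map of its complement.
\begin{itemize}
\item[1.] The components of the interior of $X$ are Jordan domains. The closures of two of them have at most one common point.
\item[2.] Let $L$ be a connected union of finitely many of these closures. Each component of $X\setminus L$, called a \emph{limb}, has exactly one limit point in $L$, called its \emph{root}. The retraction $\rho_L:X\to L$ which sends each limb to its root is continuous. If a continuum $Y\subset X$ meets $L$, then $\rho_L(Y)=Y\cap L$.
\item[3.] The map $\psi$ extends to a continuous surjection $\pi:\Ch\to\Ch$ with $\pi(\overline\Delta)=X$. The fiber over $z\in\partial X$ is the convex hull of $\psi^{-1}(z)$, and all other fibers are points. The set $\pi^{-1}(L)$ is the convex hull of $\T\cap\psi^{-1}(L)$, and $\pi$ is constant on each chord in its boundary.
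\end{itemize}
\end{lem}

Since the fibers of $\pi$ are connected, preimages of connected sets are connected. Hence the preimage of each limb of $\Sigma\setminus\Sigma_n$ lies in a single cap of level $n$, and
\begin{equation}\label{dich}
\text{each piece lies in $C_n$ or in a cap of level $n$.}
\end{equation}
Write $\rho_n$ for the retraction onto $\Sigma_n$. In a thin tree of disks, the maximal diameter of the caps of level $n$ tends to zero, by the third condition of Definition~\ref{thin}. So $\rho_n\to{\rm id}$ uniformly on $\Sigma$.

\begin{lem}\label{arc}
If $\Sigma$ is a thin tree of disks, every non-degenerate continuum $Y\subset\partial\Sigma$ contains an arc of some $\partial U_i$.
\end{lem}

\begin{proof}
For large $n$ the continuum $\rho_n(Y)$ is not a point. Then $Y$ is not contained in a limb, so it meets $\Sigma_n$. Thus $Y\cap\Sigma_n=\rho_n(Y)$ is a non-degenerate continuum in the finite graph $\partial U_0\cup\dots\cup\partial U_n$.
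\end{proof}

We need two approximation theorems for surfaces. In both, the error may be any prescribed positive continuous function on the target.
\begin{itemize}
\item A proper surjection between open subsets of $\Ch$ whose fibers are points or compact convex sets can be approximated by homeomorphisms. This is the two-dimensional case of the theorem on cell-like maps \cite{Si}; see also \cite[\S25]{Da}.
\item A homeomorphism between open subsets of $\Ch$, which is a diffeomorphism near a relatively closed subset, can be approximated by diffeomorphisms agreeing with it on that subset \cite[\S6]{Mu}.
\end{itemize}
Apply the first theorem to $\pi$ over the open set $\Ch\setminus(\Sigma_n\cup\psi(\{y\ge c\}))$, with an error tending to zero at the boundary. This gives

\begin{lem}\label{approx}
Let $n\ge0$ and $c>0$. There are continuous maps $q:\Ch\to\Ch$, arbitrarily close to $\pi$, which agree with $\pi$ on $C_n\cup\{y\ge c\}$ and map $\Ch\setminus C_n$ homeomorphically onto $\Ch\setminus\Sigma_n$.
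\end{lem}

The last lemma takes the place of David's theorem.

\begin{lem}\label{qc}
Let $K\ge1$, $\eta>0$, and let $Y\subset\Ch$ be compact. There is an $\alpha>0$ with the following property. Let $w$ be a $K$-quasiconformal map fixing $0$, $1$ and $\infty$, whose Beltrami coefficient vanishes outside a set $N$ of area less than $\alpha$. Then $\dist(w,{\rm id})<\eta$ and $\area w(Y\cup N)<\area Y+\eta$.
\end{lem}

\begin{proof}
As $\alpha\to0$, the Beltrami coefficients tend to zero in measure, so $w\to{\rm id}$ uniformly. Then $w(Y)$ lies in an arbitrarily small neighborhood of $Y$. Also $\area w(N)\to0$ by the area distortion theorem. See \cite{AIM} for both facts.
\end{proof}

\section{The tree of drops of a premodel}

\begin{defi}
A \emph{premodel} is an orientation preserving branched covering $F:\Ch\to\Ch$ of degree $d\ge2$, with $F^{-1}(\infty)=\{\infty\}$, together with a bounded Jordan domain $Z$, such that
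\begin{itemize}
\item[1.] $F$ is holomorphic off $\overline Z$,
\item[2.] $F|\overline Z$ is topologically conjugate to an irrational rotation of $\overline\Delta$, and $\partial Z$ contains a critical point,
\item[3.] the set $K_F$ of points with bounded orbit is a full, locally connected continuum, and $Z$ is a component of its interior.
\end{itemize}
\end{defi}

By \cite{Pe}, $F_\theta$ is a premodel for every irrational $\theta$. If $P$ is as in Theorem~\ref{thm1}, then an iterate of $P$ fixing the Siegel disk is a premodel. Indeed, local connectivity implies that the disk is a Jordan domain, and that its cycle has a critical point on the boundary \cite[\S18]{Mi}.

A \emph{drop} is a component of $F^{-k}(Z)$ for some $k\ge0$. Drops are components of the interior of $K_F$. Let $\mathcal D$ be the set of drops which can be joined to $Z$ by a finite chain of drops in which consecutive closures meet. There is a drop other than $Z$ attached at the critical point on $\partial Z$, so $\mathcal D\ne\{Z\}$. Define
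$$
\Sigma=\overline{\bigcup_{U\in\mathcal D}U}.
$$
Since $F$ maps chains to chains, $F(\Sigma)\subset\Sigma$. List $\mathcal D$ as $U_0=Z,U_1,\dots$ in such a way that each $\Sigma_n$ is connected.

\begin{pro}\label{tree}
The set $\Sigma$ is a thin tree of disks, and $\partial\Sigma\subset\partial K_F$. If all the finite critical points of $F$ lie on $\partial Z$, then $\Sigma=K_F$.
\end{pro}

We prove this in three lemmas.

\begin{lem}\label{lc}
The set $\Sigma$ is a full, locally connected continuum, the components of its interior are the $U_i$, and $\bigcup E_n$ is dense in $\T$. If $V\notin\mathcal D$ is a component of the interior of $K_F$, then $\overline V\cap\Sigma$ has at most one point.
\end{lem}

\begin{proof}
Apply Lemma~\ref{top} to $K_F$, and let $\rho_n:K_F\to\Sigma_n$ be the retraction. The sets $\Sigma_n$ converge to $\Sigma$ in the Hausdorff metric. As $K_F$ is locally connected, each $z\in\Sigma$ is joined to $\Sigma_n$ by a subcontinuum of $K_F$ whose diameter tends to zero with $n$, uniformly in $z$. This continuum contains $\rho_n(z)$. So $\rho_n\to{\rm id}$ uniformly on $\Sigma$.

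The closure of a limb is attached to the rest of $K_F$ only at its root, and $\Sigma$ is connected. Hence the fibers of $\rho_n|\Sigma$ are connected. Write $\Sigma_n$ as a finite union of small continua and take their preimages under $\rho_n|\Sigma$. This expresses $\Sigma$ as a finite union of arbitrarily small continua, so $\Sigma$ is locally connected.

Let $V$ be as in the statement. It is disjoint from $\Sigma$, and every $\rho_n$ is constant on $\overline V$. Thus $\overline V\cap\Sigma$ has at most one point. A bounded component of $\C\setminus\Sigma$ would lie in the interior of $K_F$, and would therefore be such a $V$ with $\partial V\subset\Sigma$. This is impossible, so $\Sigma$ is full. Since every such $V$ misses $\Sigma$, the interior of $\Sigma$ is $\bigcup U_i$.

From now on $\psi$ is the Riemann map of $\Ch\setminus\Sigma$. Suppose an open arc $I\subset\T$ misses all the $E_n$. Then every $\rho_n$ is constant on $\psi(I)$, and so $\psi$ is constant on $I$. This is impossible for a conformal map.
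\end{proof}

The next lemma says that $\Sigma$ is completely invariant near its drops, whatever the other critical orbits may do.

\begin{lem}\label{ext}
The map $f=\psi^{-1}\circ F\circ\psi$ extends analytically to a neighborhood of $\bigcup E_n$. On $\T$ the extension is a local diffeomorphism into $\T$, and it satisfies $\psi\circ f=F\circ\psi$.
\end{lem}

\begin{proof}
Let $z\in\partial U_i$. We claim that $F^{-1}(\Sigma)$ and $\Sigma$ coincide near $z$. If not, there are points $z_k\to z$ with $z_k\notin\Sigma$ and $F(z_k)\in\Sigma$. Since $F$ is open, we may move $z_k$ slightly so that $F(z_k)\in\Sigma_l$ for some $l=l(k)$. Take $l$ so large that also $F(\overline{U_i})\subset\Sigma_l$.

By Lemma~\ref{lc} there are continua $\gamma_k\subset\Sigma$ joining $F(z_k)$ to $F(z)$, with $\diam\gamma_k\to0$. By Lemma~\ref{top} we may replace $\gamma_k$ with $\gamma_k\cap\Sigma_l$. The component of $F^{-1}(\gamma_k)$ through $z_k$ maps onto $\gamma_k$, and its diameter tends to zero. So it contains $z$ when $k$ is large. Therefore $z_k$ lies in the component of $F^{-1}(\Sigma_l)$ which contains $\overline{U_i}$. That component is a connected union of finitely many closed drops, so it lies in $\Sigma$. This contradiction proves the claim.

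It follows that $f$ is defined and holomorphic on the outer side of $\T$ near each point of $\bigcup E_n$. There $|f|>1$, and $|f|\to1$ at $\T$ because $F(\Sigma)\subset\Sigma$. Now apply the reflection principle. The derivative does not vanish on $\T$, since $f$ preserves the two sides of $\T$.
\end{proof}

\begin{lem}\label{cover}
There is a $C>0$ such that, for every $k\ge1$, the set $E_0$ is covered by at most $Ck$ arcs of total length at most $C2^{-k}$.
\end{lem}

\begin{proof}
The compact set $E_0$ is forward invariant under $f$. It is not all of $\T$, since $\mathcal D\neq\{Z\}$. It contains no periodic point, since $\partial Z$ contains none.

We use Ma\~n\'e's theorem \cite{Ma}: for a $C^2$ map of the circle, a compact forward invariant proper subset which contains no critical point and no non-repelling periodic point is uniformly expanding. Extend $f$ from a small neighborhood of $E_0$ to a smooth map of $\T$ and apply this theorem. We get an $N\ge1$ and a neighborhood $W$ of $E_0$ in $\T$ on which $|(f^N)'|\ge2$ and $\psi\circ f^N=F^N\circ\psi$.

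Next we show that
\begin{equation}\label{mult}
\text{$f^j$ is at most $D$-to-one on $E_0$ for all $j\ge1$, where $D=2^{d-1}$.}
\end{equation}
Suppose several points of $E_0$ have the same image $\zeta$ under $f^j$. Since $F$ is injective on $\partial Z$, they have the same image $z$ under $\psi$. Pull back a short outer radial segment at $\zeta$ to each of these points, and apply $\psi$. We get distinct arcs which end at $z$ and have the same image under $F^j$. Their number is at most the local degree of $F^j$ at $z$. The orbit of $z$ meets each critical point at most once, so this degree is at most $D$. This proves (\ref{mult}). In particular $2^k|E_0|\le2\pi D$ for all $k$, where $|\cdot|$ denotes length. So $|E_0|=0$.

Call a wake of level $0$ \emph{ordinary} if it lies in $W$ and the $\psi$-image of its interior misses $F^{-N}(\overline Z)$. Call it \emph{exceptional} otherwise. Only finitely many wakes are not contained in $W$. The set $F^{-N}(\overline Z)$ is a finite union of closed drops, and by Lemmas~\ref{top} and~\ref{lc} each of these meets at most one limb of $\Sigma\setminus\overline Z$. So there are only finitely many exceptional wakes.

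The map $f^N$ sends the interior of an ordinary wake into $\T\setminus E_0$, and its end points into $E_0$. So it sends the wake onto another wake, at least twice as long. Hence each wake becomes exceptional after a least number $j\ge0$ of applications of $f^N$. We call $j$ its depth. A wake of depth $j$ has length at most $2\pi2^{-j}$. By (\ref{mult}), applied to end points, the number of wakes of depth $j$ is bounded independently of $j$. Removing from $\T$ the interiors of all the wakes of depth less than $k$ leaves the required arcs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tree}]
Let $\nu$ be a probability measure on $E_0$. By Lemma~\ref{cover} and the Cauchy--Schwarz inequality,
$$
(\nu\times\nu)\{(\zeta,\zeta'):|\zeta-\zeta'|\le C2^{-k}\}\ge\frac1{Ck}.
$$
The sum over $k$ diverges, so $\nu$ has infinite logarithmic energy. Thus $E_0$ has zero capacity. Each $E_n$ is mapped into $E_0$ by an iterate of $f$, which is a local diffeomorphism. So $E_n$ has zero capacity too. With Lemma~\ref{lc}, this shows that $\mathcal D$ is infinite, that $\Sigma$ is a thin tree of disks, and that $\partial\Sigma\subset\partial K_F$.

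Now suppose all the finite critical points lie on $\partial Z$. Then $F^{-k}(\overline Z)$ is connected for every $k$, so all drops belong to $\mathcal D$. On $\Ch\setminus K_F$ the map $F$ is conformally conjugate to $z\mapsto z^d$, for which the iterated preimages of any point of $\T$ are dense in $\T$. Hence $\partial K_F\subset\Sigma$. Since $\Sigma$ is full, $\Sigma=K_F$.
\end{proof}

\section{Proof of the theorems}

In this section we assume the Main Lemma.

\begin{proof}[Proof of Theorem~\ref{thm3}]
Take $s_0>0$ small and $r<1$ close to $1$. Put
$$
h_0=g\ \text{ on }\psi(\{y\ge s_0/2\}),\qquad
h_0(z)=g_0\big(\kappa_0^{-1}(r\kappa_0(z))\big)\ \text{ on }\overline{U_0}.
$$
These are orientation preserving embeddings of two disjoint closed disks, with disjoint images. So $h_0$ extends to a homeomorphism of $\Ch$. It is $(0,s_0,\epsilon_0)$-admissible for any $\epsilon_0$ larger than the diameter of the sphere.

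Choose a small $\epsilon_1>0$. The Main Lemma gives $(n_k,s_k,\epsilon_k)$-admissible homeomorphisms $h_k$ with $n_k\to\infty$ and $s_k\to0$. Once $h_k$ is constructed, for $k\ge1$, we choose
\begin{equation}\label{eps}
\epsilon_{k+1}\le\min\Big\{\frac{\epsilon_k}{2},\ \frac16\min_{i\le n_k}\diam h_k(U_i)\Big\}.
\end{equation}
By the first assertion of the Main Lemma, $h_k$ converges uniformly to a continuous surjection $h$, and $\dist(h,h_1)\le12\epsilon_1$. Apply the first two assertions to the step from $h_0$ to $h_1$. They show that $h$ is as close as we wish to $g$ and $g_0$ on any given compact sets, provided that $s_0$, $1-r$ and $\epsilon_1$ are small. In particular we may assume that $h$ is not constant on $A$.

On $\Sigma_{n_k}$ we have $\dist(h,h_k)\le2\epsilon_{k+1}$. By (\ref{eps}), $h$ is not constant on any $U_i$. So by Hurwitz's theorem $h$ is conformal on $A$ and on every $U_i$.

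We now prove that $h$ is injective. A uniform limit of homeomorphisms of the sphere has connected fibers. If a fiber meets $A$ or some $U_i$, it has an isolated point, and so it is a single point. Any other fiber is a continuum in $\partial\Sigma$. If it were not a point, it would contain an arc of some $\partial U_i$ by Lemma~\ref{arc}. Then the conformal map $h\circ\kappa_i^{-1}$ would be constant on an arc of $\T$, which is impossible. Hence $h$ is a homeomorphism.

Finally, by Hurwitz's theorem each point of $h(\Ch\setminus\partial\Sigma)$ belongs, for all large $k$, to the set whose area is $a(h_k)$. Fatou's lemma gives
$$
\area h(\Ch\setminus\partial\Sigma)\le\liminf_{k\to\infty}a(h_k)\le a(h_0)+2\epsilon_1 .
$$
Since $a(h_0)\le\area g(A)+\area g_0(U_0)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $F$ be an iterate of $P$ which fixes the Siegel disk, and let $\Sigma$ be given by Proposition~\ref{tree}. Take Riemann maps as charts, so that conformality has its usual meaning. Choose $g$ and $g_0$ with disjoint images of very small area, and with $g_0$ not a M\"obius transformation. Theorem~\ref{thm3} gives a homeomorphism $h$ which is conformal off $\partial\Sigma\subset J$, and for which the complement of $h(J)$ has area less than $\eta$. If $h$ is close enough to $g_0$ on a closed disk in $U_0$, then $h$ is not M\"obius.
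\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
By \cite{PZ}, $J(P_\theta)$ is locally connected and has zero area. Theorem~\ref{thm1} gives a homeomorphism $h$, conformal off $J(P_\theta)$, which maps $J(P_\theta)$ onto a set of positive area. This proves the first assertion. It also shows that $h$ is not quasiconformal.

Let $P$ be a quadratic polynomial with a Siegel cycle of rotation number $\theta$. An iterate of $P$ has a quadratic-like restriction which is hybrid equivalent to $P_\theta$ \cite{DH2}. So $J(P)$ contains $X=\xi(J(P_\theta))$ for some quasiconformal map $\xi$ of $\Ch$. The map $h\circ\xi^{-1}$ has bounded dilatation off $X$. Hence $w\circ h\circ\xi^{-1}$ is conformal off $X$ for some quasiconformal map $w$ of $\Ch$. It is not M\"obius, because $h$ is not quasiconformal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Proposition~\ref{tree}, $K_{F_\theta}$ is a thin tree of disks whose interior components are the drops. For a drop $U$, let $k\ge0$ be least with $F_\theta^k(U)=\Delta$, and take $\kappa\circ F_\theta^k$ as the chart of $U$. In these charts, $F_\theta$ acts on each drop as the identity or as $R_\theta$. It is also holomorphic on $A$. Now apply Theorem~\ref{thm3} to maps $g$ and $g_0$ whose images have small area.
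\end{proof}

\section{Proof of the Main Lemma}

\subsection{Proof of Lemma~\ref{height}}

For $\beta>0$ let $\mathcal P(\beta)$ be the set of continuous functions $v\ge0$ on $\{y\ge0\}$ which are Lipschitz on $\T$, harmonic in $\{y>0\}$, and satisfy
$$
v(\infty)\le\beta,\qquad v(x,y)\le v(x,0)+\beta y\quad\text{for all }y\ge0 .
$$
By the maximum principle, $v(x,y+c)-v(x,y)\le\beta c$ for all $y,c\ge0$. So $\partial v/\partial y\le\beta$. If $v\in\mathcal P(\beta)$, $v'\in\mathcal P(\beta')$ and $t>0$, then $tv+v'\in\mathcal P(t\beta+\beta')$. Let $[v]$ be the harmonic extension of the boundary function $\min\{1,v\}$. Since $[v]\le\min\{1,v\}$ everywhere, we also have $[v]\in\mathcal P(\beta)$.

\medskip
\noindent\textbf{Claim.} For every $n$ and every $\beta>0$ there is a $v\in\mathcal P(\beta)$ with $v\ge1$ on $E_n$.
\medskip

Since $E_n$ is compact and has zero capacity, Evans' theorem \cite[\S5.5]{Ra} gives a probability measure $\nu$ on $E_n$ whose logarithmic potential is infinite at every point of $E_n$. For $|z|>1$ put
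$$
V(z)=\int\log\frac{2}{|1-\zeta/z|}\,d\nu(\zeta).
$$
This function is positive and harmonic, and $V(\infty)=\log2<1$. Also $\partial V/\partial y<1/2$, because ${\rm Re}\,\big(a/(1-a)\big)>-1/2$ for $|a|<1$. By Fatou's lemma, $V$ tends to infinity at every point of $E_n$. So $v(z)=\beta V(e^cz)$ is as required when $c>0$ is small. This proves the claim.

Fix a small $\beta>0$. We define integers $n_1<\dots<n_M$, starting from the given $n_1$, and functions $u_1,\dots,u_M$. Let $v_k$ denote the function given by the claim for $E_{n_k}$ and $\beta$. Put $u_1=[v_1]$. Given $u_k$, choose $n_{k+1}>n_k$ such that
\begin{equation}\label{osc}
\text{$u_k$ oscillates by at most $\frac1{2M}$ on each wake of level $n_{k+1}$,}
\end{equation}
and put
$$
u_{k+1}=[\,2Mu_k+v_{k+1}\,].
$$
Then $0\le u_1\le\dots\le u_M\le1$, and $u_k=1$ on $E_{n_k}$. Moreover $u_k\in\mathcal P((3M)^k\beta)$.

Extend $u_k$ to $\overline\Delta$ by
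$$
u_k(p)=\max\big\{c:\ p\in\conv\{\zeta\in\T:u_k(\zeta)\ge c\}\big\}.
$$
The set $\{u_k\ge c\}\cap\overline\Delta$ is the convex hull of a compact subset of $\T$, so it is compact. The set $\{u_k>c\}\cap\overline\Delta$ is the convex hull of an open subset of $\T$, so it is open in $\overline\Delta$. Thus the extension is continuous. It equals $1$ on $C_{n_k}$. Its superlevel sets in $\overline\Delta$ are convex and contain $o$, so it is non-increasing along segments from $o$. For any closed arc $I\subset\T$,
\begin{equation}\label{capbound}
\min_Iu_k\le u_k\le\max_Iu_k\quad\text{on }\conv I .
\end{equation}
The upper bound holds because $\conv I$ is disjoint from the convex hull of any compact subset of $\T\setminus I$.

Let $u=u_1+\dots+u_M$. The first assertion of the lemma holds if $M(3M)^M\beta\le m$. The second has just been proved.

For the third, let $Q$ be a piece. Suppose $k<M$ and $\max_Qu_k\ge1/M$. We show that $u_{k+1}=1$ on $Q$. This is clear if $Q\subset C_{n_{k+1}}$. Otherwise, by (\ref{dich}), $Q\subset\conv I$ for a wake $I$ of level $n_{k+1}$. By (\ref{capbound}) and (\ref{osc}) we have $u_k\ge1/(2M)$ on $I$. So $u_{k+1}=1$ on $I$, and hence on $Q$.

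Now consider the first $k$, if there is one, with $\max_Qu_k\ge1/M$. On $Q$ the earlier terms of $u$ add up to at most $1$, the term $u_k$ lies in $[0,1]$, and all later terms are equal to $1$. If there is no such $k$, then $u\le1$ on $Q$. In both cases $u$ oscillates by at most $2$ on $Q$. \qed

\subsection{Proof of Lemma~\ref{interp}}

Choose smooth paths $\zeta_j(t)=e^{i\alpha_j(t)}$, $0\le t\le1$, from $\zeta_j$ to $\omega_j$, such that the $k$ points are distinct at each time. Let $a_t$ be the polynomial of degree less than $2k$ which has the value $i\alpha_j'(t)$ and derivative zero at $\zeta_j(t)$, for every $j$. Put
$$
b_t(z)=\Big(1+\sum_{j=1}^k\frac{\zeta_j(t)+z}{\zeta_j(t)-z}\Big)^{-1}.
$$
This rational function has no poles in $\overline\Delta$. Its zeros in $\overline\Delta$ are the points $\zeta_j(t)$, and they are simple. On $\T$ we have ${\rm Re}\,b_t=|b_t|^2$. Since ${\rm Re}\,a_t$ vanishes to second order at each $\zeta_j(t)$, there is a constant $C$ such that, for all $t$, we have ${\rm Re}\,(a_t-Cb_t)<0$ on $\T$ away from these points.

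Consider the equation $\dot z=z\,(a_t(z)-Cb_t(z))$. The paths $\zeta_j(t)$ are solutions. At all other points of $\T$ the vector field points strictly inwards. So every other solution starting in $\overline\Delta$ lies in $\Delta$ for $t>0$. The time-one map is the required $\phi$. \qed

\subsection{The collar and the fingers}

Let $h$ be $(n,s,\epsilon)$-admissible and put $\eta=\epsilon'/100$.

The \emph{track} of angle $x$ is the segment from $o$ to $e^{ix}$, followed by the radial ray from $e^{ix}$ to infinity. Each point other than $o$ and $\infty$ lies on exactly one track, and this defines its \emph{angle}. Since $C_n$ is convex and has $o$ in its interior, each track crosses $\partial C_n$ at one point, which depends continuously on $x$. So there is a homeomorphism $\Lambda$ from $\{y\ge0\}$ onto the closure of $\Ch\setminus C_n$ which preserves angles and is the identity on $\{y\ge s/2\}$.

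Take $q$ from Lemma~\ref{approx}, with $c=s/2$, very close to $\pi$. The map $h\circ q\circ\Lambda$ is a homeomorphism of $\{y>0\}$ onto $\Ch\setminus h(\Sigma_n)$, and it is conformal in $\{y>s/2\}$. Approximate it by a diffeomorphism, without changing it on $\{y\ge s\}$, and with an error tending to zero at $\T$. We obtain a continuous map $\Gamma:\{y\ge0\}\to\Ch$ such that
\begin{itemize}
\item[1.] $\Gamma$ is an orientation preserving diffeomorphism of $\{y>0\}$ onto $\Ch\setminus h(\Sigma_n)$,
\item[2.] $\Gamma=h\circ\psi$ on $\{y\ge s\}$,
\item[3.] $\dist(\Gamma,h\circ\pi\circ\Lambda)\le\epsilon$ everywhere, and $\Gamma=h\circ\pi\circ\Lambda$ on $\T$.
\end{itemize}
The map $\Lambda$ sends each wake of level $n$ onto its chord. So $\Gamma$ is constant on each such wake. The part of a track between $\partial C_n$ and $\T$ is a point or lies in a cap of level $n$. So admissibility gives
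\begin{equation}\label{gamma}
\dist(\Gamma,h\circ\psi)\le3\epsilon\quad\text{on }\{y\ge0\}.
\end{equation}

We now make three choices, in this order. Choose $\delta>0$ such that
\begin{equation}\label{delta}
\dist\big(\Gamma(x,y),\Gamma(x',y')\big)\le\eta\quad\text{whenever }|x-x'|\le\delta\text{ and }|y-y'|\le\delta .
\end{equation}
Choose $M$ such that $b=s/(M+1)$ satisfies $3b\le\delta$. Choose $n_1>n$ such that all wakes of level $n_1$ are shorter than $\delta/3$.

Let $m>0$ be small, and let $u$ be given by Lemma~\ref{height}. Let $u^*$ be the harmonic conjugate of $u$ in $\{y>0\}$ with $u^*(\infty)=0$. It is continuous up to $\T$, since $u$ is Lipschitz on $\T$. We have $\partial u^*/\partial x=\partial u/\partial y\le m$. As $u^*$ is periodic in $x$ with mean zero,
\begin{equation}\label{conj}
|u^*|\le2\pi m,\quad\text{and the total variation of $u^*$ on $\T$ is at most }4\pi m .
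\end{equation}
Define
$$
G(x,y)=\big(x-bu^*(x,y),\ y+s-bu(x,y)\big),\qquad G(\infty)=\infty .
$$
In the coordinate $y+ix$ this map is holomorphic, and its derivative has real part at least $1-bm$. Assume $bm\le1/2$. Then $G$ is injective on $\{y\ge0\}$ and conformal in $\{y>0\}$. The function
$$
X(x)=x-bu^*(x,0)
$$
defines an increasing homeomorphism of the circle. The image of $G$ is the region on and above the graph $x\mapsto(X(x),\,s-bu(x,0))$. It is the union of $\{y\ge s\}$ and the set of \emph{fingers}
$$
N=\{(X(x),t):\ s-bu(x,0)\le t\le s\}\subset\{b\le y\le s\}.
$$

\subsection{The area estimate}

The mean of $u$ over $\T$ is $u(\infty)\le m$. By (\ref{conj}), the area of $N$ in the coordinates $(x,y)$ is
\begin{equation}\label{area}
b\int_0^{2\pi} u(x,0)\,dX(x)\le2\pi bm+4\pi b^2Mm .
\end{equation}
On the compact annulus $\{b\le y\le s\}$, the diffeomorphism $\Gamma$ has bounded Jacobian and dilatation at most some $K$. These bounds do not depend on $m$.

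Let $w$ be the quasiconformal map fixing $0$, $1$ and $\infty$ whose Beltrami coefficient is that of $\Gamma^{-1}$ on $\Gamma(N)$, and is zero elsewhere. Then $w\circ\Gamma\circ G$ is conformal in $\{y>0\}$, and $w$ is conformal on $h(U_0),\dots,h(U_n)$. Put $Y=h(\Sigma_n\cup\psi(\{y\ge s\}))$. By (\ref{area}) and Lemma~\ref{qc}, we can fix $m$ so small that
\begin{equation}\label{w}
\dist(w,{\rm id})<\eta,\qquad \area w\big(Y\cup\Gamma(N)\big)<a(h)+\eta .
\end{equation}
By (\ref{conj}) and Harnack's inequality, we may require at the same time that
\begin{equation}\label{small}
b|u^*|\le\delta/3\ \text{ on }\{y\ge0\},\qquad bu\le\delta/2\ \text{ on }\{y\ge\epsilon'/2\}.
\end{equation}

Now $G$ is fixed. Choose $c>0$, smaller than $s/4$, $\delta/2$ and $\epsilon'/2$, such that
\begin{equation}\label{c}
\diam\,\Gamma G\big(\{x\}\times[y,y+2c]\big)\le\eta\quad\text{for all $x$ and all $y\ge0$.}
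\end{equation}
We will take $s'=2c$.

\subsection{Placing the pieces}

We define a homeomorphism $\Theta$ from the closure of $\Ch\setminus C_n$ onto $\{y\ge0\}$. On $\{y\ge c\}$ put
$$
\Theta(x,y)=G(x,y-c).
$$
Let $R$ be the closed annulus between $\partial C_n$ and $\{y=c\}$, and let $p\in R$ have angle $x$. Put $\bar u(p)=u(p)$ if $p\in\overline\Delta$, and $\bar u(p)=u(x,0)$ otherwise. Let $\lambda(p)\in[0,1]$ be the normalized arc length parameter along the part of the track in $R$, with $\lambda=0$ on $\partial C_n$. Set
$$
t(p)=s-b\,\bar u(p)-b\,(1-\lambda(p)).
$$
By the second assertion of Lemma~\ref{height}, $t$ increases strictly along each track, from $0$ to $s-bu(x,0)$. For $t\ge0$ let
$$
X_t(x)=x+\min\{1,t/b\}\,(X(x)-x).
$$
Each $X_t$ is an increasing homeomorphism of the circle, within $\delta/3$ of the identity. Define
$$
\Theta(p)=\big(X_{t(p)}(x),\ t(p)\big),\qquad p\in R .
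$$
This is a homeomorphism of $R$ onto the region between $\T$ and the graph $G(\T)$. Since $s-bu\ge b$, the two definitions agree on $\{y=c\}$. On $\partial C_n$ we have $\Theta=\Lambda^{-1}$. So
$$
H=
\begin{cases}
h\circ\pi&\text{on }C_n,\\
\Gamma\circ\Theta&\text{on }\Ch\setminus C_n
\end{cases}
$$
is continuous on $\Ch$, and it maps $\Ch\setminus C_n$ homeomorphically onto $\Ch\setminus h(\Sigma_n)$.

\begin{lem}\label{H}
The map $H$ has the following properties.
\begin{itemize}
\item[1.] $\diam H(Q)\le2\eta$ for every piece $Q\not\subset C_n$.
\item[2.] $\diam H(\{x\}\times[y,y+2c])\le2\eta$ for all $x$ and all $y\ge0$.
\item[3.] $\dist(H,h\circ\pi)\le5\epsilon+\eta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Q\not\subset C_n$ be a piece. By (\ref{dich}) it lies in the cap over a wake $I$ of level $n$. So $Q\subset R$, and the angles of its points belong to $I$. There are two cases.

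In the first case, $Q\subset C_{n_1}$. Then $u=M$ on $Q$, so $t\le b$ on $Q$. By (\ref{delta}), $H(Q)$ lies within $\eta$ of $\Gamma(I)$, which is a single point.

In the second case, $Q$ lies in a cap of level $n_1$. Then the angles of its points differ by at most $\delta/3$. So the first coordinate of $\Theta$ oscillates by at most $\delta$ on $Q$. By the third assertion of Lemma~\ref{height}, the second coordinate oscillates by at most $3b\le\delta$. So $\diam H(Q)\le\eta$ by (\ref{delta}). This proves the first assertion.

On the segment $\{x\}\times[0,c]$ the function $\bar u$ is constant. So both coordinates of $\Theta$ oscillate by at most $\delta$ there, and the $H$-image of the segment has diameter at most $\eta$. Together with (\ref{c}), this gives the second assertion.

For the third, let $p\notin C_n\cup\{\infty\}$ have angle $x$, and let $t$ be the second coordinate of $\Theta(p)$. By (\ref{small}), (\ref{delta}) and (\ref{gamma}), the point $H(p)$ is within $\eta+3\epsilon$ of $h\psi(x,t)$. If $p\in R$, then $0\le t\le s$. If $p=(x,y)$ with $y\ge c$, then $|t-y|\le s$. In both cases admissibility shows that $h\psi(x,t)$ is within $2\epsilon$ of $h\pi(p)$.
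\end{proof}

The map $H$ is constant on the fibers of $\pi$ in $C_n$, and it oscillates by at most $2\eta$ on all the other fibers. By compactness there is an $\eta'>0$ such that
$$
\dist(\pi(p),\pi(p'))\le\eta'\quad\text{implies}\quad\dist(H(p),H(p'))\le3\eta .
$$
Take $q'$ from Lemma~\ref{approx}, for the present $n$ and $c$, with $\dist(q',\pi)\le\eta'$. The maps $q'$ and $H$ are surjective and have the same fibers. So there is a homeomorphism $\tilde h$ of $\Ch$ with $\tilde h\circ q'=H$. Given $p$, choose $p'$ with $q'(p')=\pi(p)$. Then $\tilde h(\pi(p))=H(p')$ and $\dist(\pi(p),\pi(p'))\le\eta'$. Hence $\dist(\tilde h\circ\pi,H)\le3\eta$.

Put $\hat h=w\circ\tilde h$. By (\ref{w}),
\begin{equation}\label{hat}
\dist(\hat h\circ\pi,H)\le4\eta .
\end{equation}
Moreover,
\begin{equation}\label{formula}
\hat h=w\circ h\ \text{ on }\Sigma_n,\qquad \hat h\psi(x,y)=w\,\Gamma\,G(x,y-c)\ \text{ for }y\ge c .
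\end{equation}
So $\hat h$ is conformal on $U_0,\dots,U_n$ and on $\psi(\{y>c\})$. By Lemma~\ref{H} and (\ref{hat}),
\begin{equation}\label{ten}
\diam\hat h(U_i)\le10\eta\ \text{ for }i>n,\qquad \diam\hat h\psi\big(\{x\}\times[y,y+2c]\big)\le10\eta\ \text{ for }y\ge0 .
\end{equation}

\subsection{Making the new disks conformal}

Choose $n'>n$ such that $\hat h\circ\pi$ maps every cap of level $n'$ to a set of diameter less than $\eta$. For each $i$ with $n<i\le n'$, mark the finitely many points where $\overline{U_i}$ meets some other $\overline{U_j}$ with $j\le n'$. Mark one more point of $\partial U_i$ if necessary, so that there are at least two.

The set $\Sigma_{n'}$ is a finite union of closed Jordan domains which touch at finitely many points. So we can thicken each arc of $\partial U_i$ between consecutive marked points slightly outwards, keeping its end points fixed. This gives pairwise disjoint Jordan domains $W_i$, $n<i\le n'$, such that
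\begin{itemize}
\item[1.] $W_i$ contains $\overline{U_i}$ except for its marked points, which lie on $\partial W_i$,
\item[2.] $W_i$ misses $\psi(\{y\ge c\})$ and every other $\overline{U_j}$ with $j\le n'$,
\item[3.] $\diam\hat h(W_i)\le11\eta$.
\end{itemize}

Choose Jordan domains $V_i\subset\hat h(U_i)$, of total area less than $\eta$, such that $\partial V_i$ passes through the $\hat h$-images of the marked points of $U_i$. A thin neighborhood of a star joining these points will do. Combine Lemma~\ref{interp} with the chart $\kappa_i$ and a Riemann map of $V_i$. We get an embedding $\phi_i$ of $\overline{U_i}$, conformal on $U_i$, which agrees with $\hat h$ at the marked points and sends all other points into $V_i$.

Each of the sets $W_i\setminus\overline{U_i}$ and $\hat h(W_i)\setminus\phi_i(\overline{U_i})$ consists of one Jordan domain for each arc between consecutive marked points. By the Schoenflies theorem, $\phi_i$ extends to a homeomorphism of $\overline{W_i}$ onto $\hat h(\overline{W_i})$ which agrees with $\hat h$ on $\partial W_i$. Let $h'$ be this extension on each $W_i$, and let $h'=\hat h$ elsewhere. Then $h'$ is a homeomorphism of $\Ch$ fixing $\infty$, and
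\begin{equation}\label{last}
\dist(h',\hat h)\le11\eta .
\end{equation}
The formulas (\ref{formula}) hold for $h'$ as well.

We finish by checking the assertions of the Main Lemma, with $s'=2c<s/2$.

The map $h'$ is conformal on $U_0,\dots,U_{n'}$ and on $\psi(\{y>s'/2\})$. By the choice of $n'$, (\ref{ten}) and (\ref{last}), the sets in Definition~\ref{adm} have images of diameter at most $32\eta<\epsilon'$. So $h'$ is $(n',s',\epsilon')$-admissible.

By Lemma~\ref{H}, (\ref{hat}) and (\ref{last}), we have $\dist(h',h)\le5\epsilon+16\eta\le6\epsilon$. On $\Sigma_n$ we have $h'=w\circ h$, which is within $\eta$ of $h$. This is the first assertion.

Let $y\ge\epsilon'$. By (\ref{small}) and the choice of $c$, both coordinates of $G(x,y-c)$ are within $\delta$ of those of $(x,y+s)$. By (\ref{delta}), (\ref{w}) and (\ref{formula}), the point $h'\psi(x,y)$ is within $2\eta$ of $\Gamma(x,y+s)=h\psi(x,y+s)$. This is the second assertion.

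Finally, apart from finitely many points, the set $h'(\Sigma_{n'}\cup\psi(\{y\ge c\}))$ is contained in $w(Y\cup\Gamma(N))\cup\bigcup V_i$. By (\ref{w}) we get $a(h')\le a(h)+2\eta$. This is the third assertion, and the Main Lemma is proved. \qed

\end{document}
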